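\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Finite Elements near Black Holes]{Conforming Finite Elements for Einstein's Equations: Convergence for All Time near Kerr--de Sitter Black Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An explicit conforming finite element scheme is constructed for the nonlinear Einstein vacuum equations with a positive cosmological constant in $3+1$ dimensions. Near slowly rotating Kerr--de Sitter black holes, and without symmetry assumptions, it converges uniformly on the infinite time interval. Under a linear CFL condition, the errors in the metric and in the curvature are at most $Ch^p$, where $p$ is the order of the Runge--Kutta method and $C$ does not depend on time. The discrete solution tends exponentially to an exact Kerr--de Sitter metric, whose mass and angular momentum are correct up to $O(h^p)$.
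\end{abstract}
\subjclass[2020]{65M60, 65M12, 83C57}
\maketitle

\section{Introduction}
In vacuum, and with signature $(+,-,-,-)$, Einstein's equations read
\begin{equation}\label{ein}
\Ric(g)+\Lambda g=0 .
\end{equation}
Simulations of black holes run for times much longer than the light crossing time of the hole. The usual error bound for a hyperbolic problem, $Ce^{Kt}h^p$, gives no information beyond $t\sim\log(1/h)$. The exponential factor reflects a real danger, since discretizations of \eqref{ein} can have growing gauge modes, constraint violating modes and grid modes. Long stable evolutions were achieved in practice by combining excision, generalized harmonic gauges, constraint damping and numerical dissipation \cite{GCHM,Pre}. The question considered here is whether such a computation can be proved to remain accurate.

A finite element approach to \eqref{ein} was developed by Quenneville-B\'elair \cite{QB} through the Einstein--Bianchi system, whose unknowns are the electric and magnetic parts $\mathbf E,\mathbf B$ of the Weyl tensor. Hu and Liang \cite{HL} built conforming discrete Gradgrad-complexes for this purpose and proved a fully discrete error estimate; see also \cite{HLM}. These results concern the linearization at flat space. For nonlinear equations there are estimates on bounded time intervals in spherical symmetry; see \cite{DwR} and the references there. On black hole backgrounds, stable difference schemes have been studied for model wave equations \cite{LNRT,SKW}. On the analytic side, Hintz and Vasy \cite{HV} proved that slowly rotating Kerr--de Sitter black holes are nonlinearly stable, and Fang \cite{Fang} gave a second proof. No counterpart of their theorem seems to be known for any discretization.

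This paper provides one. Let $\Lambda>0$, and let the initial data be close to those of a Schwarzschild--de Sitter black hole. A Galerkin scheme with explicit Runge--Kutta time stepping of order $p$ and time step proportional to $h$ is shown to satisfy
\begin{equation}\label{goal}
\sup_{n\ge0}\Big(\|g_h^n-g(t_n)\|_{W^{2,\infty}}+\|\mathbf E_h^n-\mathbf E(t_n)\|_{L^\infty}+\|\mathbf B_h^n-\mathbf B(t_n)\|_{L^\infty}\Big)\le Ch^p .
\end{equation}
Moreover, on each fixed fine grid, $g_h^n$ converges exponentially to an exact Kerr--de Sitter metric, at a rate independent of $h$. The precise statement is Theorem \ref{main}. The scheme is autonomous and uses no information about the final state. The grids are unstructured, and the classical Runge--Kutta methods of orders three and four are covered. The elements are the $C^r$ elements of Hu, Lin and Wu \cite{HLW}, which extend the $C^1$ elements \cite{Zen,Zhang} at the head of the complex in \cite{HL}.

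There are three obstacles. First, the linearized gauge-fixed equations have non-decaying modes. In \cite{HV} they are removed by a gauge source which is determined globally in time, so a time stepping method cannot use it. Here the source is generated by a finite-dimensional feedback law. The control argument is classical \cite{Son,Tri}, and feedback control of coordinates is used in simulations \cite{Hem}. Second, there is no conserved positive energy, and decay at the horizons is seen only in high Sobolev norms. The Galerkin equations are therefore posed in a weighted Sobolev inner product which contains the red-shift effect of \cite{DR}, in the higher order form familiar from \cite{Vasy,War}. Third, trapped null geodesics force decay estimates to lose derivatives \cite{Sb}, so that these estimates do not survive general perturbations. This is resolved by a division of the spectrum. Up to frequencies $h^{-1+\epsilon}$, the discrete resolvent is shown to inherit the continuous one. Higher frequencies are damped by the Runge--Kutta method, which commutes exactly with the discrete operator.

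The splitting used for the resolvent is related to that of \cite{MS}. Numerical viscosity is a known tool for uniform decay of discrete damped waves \cite{EZ}. The passage to the nonlinear scheme uses Strang's expansion \cite{Str}. Like the well-balanced schemes of \cite{MDZG}, the scheme preserves stationary black holes exactly. Its polynomial degree is high, so the result should be read as a proof that \eqref{goal} can be achieved and not as a practical algorithm.

Section 2 fixes the notation and quotes the linear results needed from \cite{HV}. Section 3 constructs the inner product and the gauge. Section 4 proves global existence in this gauge. Section 5 defines the scheme and proves its linear stability. Section 6 contains the error estimate, and Section 7 some concluding comments.

\section{Notation}
Fix $\Lambda>0$ and a mass $\mathfrak m>0$ with $9\Lambda\mathfrak m^2<1$. Let $r_-<r_+$ be the positive roots of
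\[
\mu(r)=1-\frac{2\mathfrak m}{r}-\frac{\Lambda r^2}{3}.
\]
The coordinates are $(t,x)\in\R\times\R^3$, where $r=|x|$ and $t$ is the horizon penetrating time function $t_*$ of \cite[Section 3]{HV}. Let $D_0=\{r_--\epsilon_0<r<r_++\epsilon_0\}$ with $\epsilon_0>0$ small. The Kerr--de Sitter metrics form a smooth family $g_b$ of $t$-independent solutions of \eqref{ein} on a slightly larger shell. Here $b\in\R^4$ consists of the mass and the angular momentum parameter, and is close to $b_0=(\mathfrak m,0)$.

For a metric $g$ close to $g_{b_0}$, define $\beta$, $q$ and the positive definite matrix $a$ by
\[
(g^{00})^{-1}g^{\iota\nu}\partial_\iota\partial_\nu=\partial_t^2-2\beta^k\partial_k\partial_t-q^{kl}\partial_k\partial_l,\qquad a^{kl}=q^{kl}+\beta^k\beta^l .
\]
Put $\xi_r=\xi\cdot x/r$. For $g_{b_0}$ one has $\beta=\beta_r(r)x/r$ and, with some $c(r)>0$,
\begin{equation}\label{sds}
q(x,\xi):=q^{kl}\xi_k\xi_l=c\big(|\xi|^2-(1-\mu)\xi_r^2\big),\qquad \beta_r\mu'>0\ \text{ where }\mu\le0 .
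\end{equation}
The sign condition says that the coordinates cross the future horizons. Note that $\beta_r^2-a^{rr}=-c\mu$.

A Lipschitz boundary with outer normal $\boldsymbol n$ is called \emph{outflow} if $\beta\cdot\boldsymbol n+a(\boldsymbol n,\boldsymbol n)^{1/2}$ is uniformly negative on it. This holds for $\partial D_0$, and it is stable under small changes of $g$ and $\boldsymbol n$. The computational domain is a polyhedral shell $\Omega\supset\overline{D_0}$ with outflow boundary. One is obtained by approximating two spheres just outside $\overline{D_0}$ by convex polyhedra with small faces. No boundary conditions are imposed on $D_0$ or $\Omega$. Wave equations there are solved by extending the coefficients and data, and the solutions are unique by the energy estimate.

Let $\delta_g$, $\delta_g^*$ and $\mathsf G_g$ be the divergence, the symmetric gradient and the trace reversal. As in \cite{HV}, set
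\[
\Upsilon(g)=g\,g_{b_0}^{-1}\delta_g\mathsf G_g g_{b_0},\qquad \mathcal P(g)=\Ric(g)+\Lambda g-\widetilde\delta^*\Upsilon(g),\qquad \cL_b=D_{g_b}\mathcal P .
\]
Here $\widetilde\delta^*$ is $\delta^*:=\delta^*_{g_{b_0}}$ plus stationary terms of order zero, the constraint damping. The principal part of $\mathcal P(g)$ is $-\frac12g^{\iota\nu}\partial_\iota\partial_\nu g$. Write $D\Upsilon=D_{g_{b_0}}\Upsilon$, and let $g'(b')$ be the derivative of $g_b$ at $b_0$ in the direction $b'$.

\begin{theorem}[Hintz--Vasy \cite{HV}]\label{HV}
The constraint damping can be chosen so that the following statements hold.
\begin{enumerate}
\item For every sufficiently large integer $j$ there are $\alpha_0>0$, $L_0\ge0$ and a neighborhood of $b_0$ such that, for each $C_0>0$ and some $C$,
\[
\|u\|_{H^{j+1}(D_0)}\le C|\sigma|^{L_0}\big\|e^{-\sigma t}\cL_b(e^{\sigma t}u)\big\|_{H^j(D_0)}
\]
for $b$ in this neighborhood, $u\in C^\infty(\overline{D_0})$, $-\alpha_0\le\re\sigma\le C_0$ and $|\sigma|\ge C$.
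\item Let $\psi=e^{\sigma t}\sum_{i=0}^nt^i\psi_i(x)$, with $\re\sigma\ge0$ and $\psi_i\in C^\infty(\overline{D_0})$, solve $\cL_{b_0}\psi=0$. Then $D\Upsilon\psi=0$, and $\psi=g'(b')+\delta^*\omega$ for some $b'\in\mathbb C^4$ and some smooth one-form $\omega$.
\end{enumerate}
\end{theorem}

Part (1) is the essential spectral gap and its stability under a change of $b$. Part (2) combines stable constraint propagation with ungauged mode stability. See \cite[Sections 4, 5.1 and 10]{HV}, where the spectral parameter is $i\sigma$. The nonlinear stability theorem of \cite{HV} is not used.

For $D\in\{D_0,\Omega\}$ and an integer $N$ fixed below, let
\[
X_j(D)=H^{j+1}(D;\R^{10})\times H^j(D;\R^{10})\times\R^N,
\]
with inner product $(\cdot,\cdot)_j$ and norm $\|\cdot\|_j$, and let $X_j=X_j(\Omega)$. The same symbols are used on $\R^4\times X_j$. Spaces are complexified in spectral arguments, and ``smooth'' means smooth up to the boundary. The Sobolev interpolation inequalities and Moser's product, commutator and composition estimates hold on both domains by Stein's extension theorem. Constants in $\lesssim$ may depend on Sobolev indices and on the parameters of the scheme, but never on $t$, $n$ or $h$.

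\section{Einstein's Equations in a Feedback Gauge}
\subsection{The reduced system}
Choose $t$-independent one-forms $\theta_1,\dots,\theta_{N-4}$, smooth on $\overline\Omega$. Consider
\begin{equation}\label{red}
\mathcal P(g)+\widetilde\delta^*H=0,\qquad g=g_{b(t)}+u,\qquad H=\Upsilon(g_b)\big|_{b=b(t)}+\sum_i\phi_i(t)\theta_i .
\end{equation}
Put $\pi=\partial_tu$, $w=(\dot b,\phi)\in\R^N$ and $v=(u,\pi,w)$. The system is closed by the law $\dot w=\ell(v)$, where $\ell$ is a fixed linear map which depends only on the restriction of $v$ to $D_0$. Solving \eqref{red} for $\partial_t\pi$ gives an autonomous system for $U=(b,v)$,
\begin{equation}\label{sys}
\dot U=\cF(U):=\big((w_1,\dots,w_4),\,F(b,v)\big),
\end{equation}
where
\begin{gather*}
F(b,v)=A^0_gv+\big(0,\ f(x,b,u,\nabla u,\pi,w,\ell v),\ \ell v\big),\\
A_g^0v=\big(\pi,\ 2\beta^k\partial_k\pi+q^{kl}\partial_k\partial_lu,\ 0\big).
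\end{gather*}
The coefficients $\beta,q$ belong to $g=g_b+u$, and $f$ is smooth. Each $g_b$ solves \eqref{ein}, so $F(b,0)=0$. Write $A_b=D_vF(b,0)$ and $U_*=(b_0,0)$. If $\ell$ is bounded on $X_j(D_0)$, then $A_b$ generates a strongly continuous semigroup on $X_j(D)$. The smooth elements are dense and invariant, hence they form a core.

Smooth geometric data which satisfy the constraint equations and are close to those of $g_{b_0}$ give small Cauchy data for \eqref{sys} with $b(0)=b_0$, $w(0)=0$ and $\Upsilon(g)|_{t=0}=0$; see \cite[Proposition 3.10]{HV}. Such Cauchy data are called \emph{admissible}. For them $\Upsilon(g)-H$ has vanishing Cauchy data, and by the Bianchi identity it solves the wave equation $\delta_g\mathsf G_g\widetilde\delta^*(\Upsilon(g)-H)=0$. So it vanishes, and $g$ solves \eqref{ein} whatever the choice of $\theta_i$ and $\ell$.

\subsection{The red-shift inner product}
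Let $e_g(u,\pi)=|\pi-\beta\cdot\nabla u|^2+a^{kl}\partial_ku\cdot\overline{\partial_lu}$. Given $M>0$, define $\la\cdot,\cdot\ra_{j,g}$ by polarizing
\begin{equation}\label{ip}
\|v\|_{j,g}^2=\int_De^{jM\mu}\sum_{I\in\{1,2,3\}^j}e_g(\partial^Iu,\partial^I\pi)\,\mathrm dx+\|u\|_{L^2}^2+\|\pi\|_{L^2}^2+|w|^2 .
\end{equation}
This norm is equivalent to $\|\cdot\|_j$. The subscript $g_b$ is abbreviated to $b$. A cutoff function $\chi$ acts by $\chi v=(\chi u,\chi\pi,0)$.

The next theorem says that the energy can grow only through time derivatives and terms of lower order.

\begin{theorem}\label{rs}
There are $M>0$, an integer $s_*\ge3$ and $\chi\in C_c^\infty(D_0)$, independent of $\theta_i$ and $\ell$, with the following property. Let $j\ge s_*$, let $\ell$ be bounded on $X_{j-1}(D_0)$, and let $D\in\{D_0,\Omega\}$. Then for $b$ in a neighborhood of $b_0$ and $v\in X_{j+1}(D)$,
\begin{equation}\label{R}
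\re\la A_bv,v\ra_{j,b}\le-\|v\|_{j,b}^2+C\big(\|\chi A_bv\|_{j-1}^2+\|v\|_{j-1}^2\big).
\end{equation}
\end{theorem}

\begin{proof}
Let $b=b_0$ first. Set $\mathbf e=\sum_Ie_g(\partial^Iu,\partial^I\pi)$ and
\[
\mathbf f^k=\tfrac12\beta^k\mathbf e+\re\sum_Ia^{kl}\partial_l\partial^Iu\cdot\overline{(\partial^I\pi-\beta\cdot\nabla\partial^Iu)} .
\]
For every covector $\boldsymbol n$ the Cauchy--Schwarz inequality gives
\begin{equation}\label{flux}
\big|\boldsymbol n\cdot\mathbf f-\tfrac12(\beta\cdot\boldsymbol n)\mathbf e\big|\le\tfrac12a(\boldsymbol n,\boldsymbol n)^{1/2}\mathbf e .
\end{equation}
Commuting $\partial^I$ with $A_b$ and integrating by parts yields
\begin{equation}\label{id}
\begin{gathered}
\re\la A_bv,v\ra_{j,b}=\int_{\partial D}e^{jM\mu}\,\boldsymbol n\cdot\mathbf f+\int_De^{jM\mu}\mathcal Q+O(\|v\|_j\|v\|_{j-1}),\\
\mathcal Q=-jM\,\nabla\mu\cdot\mathbf f+j\mathcal Q_1+\mathcal Q_0 .
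\end{gathered}
\end{equation}
Here $\mathcal Q_0$ and $\mathcal Q_1$ are quadratic forms in $(\nabla^{j+1}u,\nabla^j\pi)$. The term $j\mathcal Q_1$ collects the $j$ commutators in which exactly one derivative of $\partial^I$ falls on a coefficient of $A_g^0$. The form $\mathcal Q_0$ comes from the first order terms of $\cL_b$ and from derivatives of $\beta,a$ in the integration by parts. Hence $|\mathcal Q_0|+|\mathcal Q_1|\le C_*\mathbf e$, with $C_*$ independent of $j$, $M$, $\theta_i$ and $\ell$. The terms containing $w$ or $\ell v$ belong to the remainder. The boundary integral is nonpositive by \eqref{flux}.

Evaluate these forms on a plane wave $(\hat u,\hat\pi)e^{ix\cdot\xi}$ with $|\xi|=1$. The principal symbol of $A_b$ maps the amplitude to $(\hat\pi,\,2i\beta\cdot\xi\,\hat\pi-q(x,\xi)\hat u)$. On its kernel, normalized by $|\hat u|=1$, one has $\hat\pi=0$ and $q(x,\xi)=0$. By \eqref{sds} this forces $(1-\mu)\xi_r^2=1$ and thus $\mu\le0$. Direct substitution gives, on the kernel,
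\[
\mathbf e=2\beta_r^2\xi_r^2,\qquad -\nabla\mu\cdot\mathbf f=c\,\beta_r\mu'\mu\,\xi_r^2\le0,\qquad \mathcal Q_1=-\beta_r\xi_r\ \xi\cdot\nabla_xq(x,\xi).
\]
At $\mu=0$ one has $\xi=\pm x/r$, and so $\mathcal Q_1=-c\beta_r\mu'<0$. Therefore there are $\delta,c_*>0$, independent of $j$, such that $\{\mu\ge-2\delta\}\subset D_0$ and $\mathcal Q_1\le-c_*\mathbf e$ on the kernel wherever $\mu\ge-\delta$.

On $\{\mu\le-\delta\}$, \eqref{sds} and \eqref{flux} give $\nabla\mu\cdot\mathbf f\ge\frac12|\mu'|(|\beta_r|-\sqrt{a^{rr}})\mathbf e$, and the coefficient has a positive lower bound. Choose first $M$ and then $s_*$ large. For $j\ge s_*$ the inequality $\mathcal Q\le-3\mathbf e$ then holds for all arguments on $\{\mu\le-\delta\}$, and on the kernel of the symbol everywhere. By compactness there is $C$ such that
\[
\mathcal Q+2\mathbf e-C\big(|\hat\pi|^2+|2i\beta\cdot\xi\,\hat\pi-q(x,\xi)\hat u|^2\big)<0
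\]
on all nonzero plane waves with $|\xi|=1$ over $\{\mu\ge-2\delta\}$.

Take $\chi_1^2+\chi_2^2=1$, with $\chi_1$ supported in $\{\mu\le-\delta\}$ and $\chi_2$ in $\{\mu\ge-2\delta\}$, and let $\chi=1$ near the support of $\chi_2$. Apply the pointwise bound to $\chi_1v$ and G\aa rding's inequality to the compactly supported $\chi_2v$. Commutators with the cutoffs are of lower order, so
\[
\int_De^{jM\mu}(\mathcal Q+2\mathbf e)\lesssim\|\chi A_bv\|_{j-1}^2+\|v\|_j\|v\|_{j-1}.
\]
This gives \eqref{R} at $b_0$ with $-\frac32$ in place of $-1$. For $b$ near $b_0$ the boundary term in \eqref{id} keeps its sign, and all other terms change by $O(|b-b_0|\|v\|_j^2)$.
\end{proof}

\subsection{The choice of the feedback}
\begin{theorem}\label{lin}
There are one-forms $\theta_i$, an integer $s>s_*$, a map $\ell$ bounded on $X_{s-1}(D_0)$, a number $\alpha\in(0,\frac12)$ and an integer $L\ge0$ such that
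\begin{equation}\label{decay}
\|e^{tA_b}v\|_j\lesssim e^{-\alpha t}\|v\|_{j+L}\qquad\text{on }\Omega
\end{equation}
for every $j\ge s$ and all $b$ in a neighborhood of $b_0$. The neighborhood may depend on $j$, while $\alpha$ and $L$ do not.
\end{theorem}

\begin{proof}
The first three steps take place on $D_0$.

\emph{Step 1: the non-decaying modes.} Let $\mathsf A$ be the generator of $\cL_{b_0}u=0$, acting on $(u,\pi)$. For $\re\sigma>-1$ and $j\ge s_*$, Theorem \ref{rs} with $w=0$ and $\ell=0$ gives
\begin{equation}\label{fred}
\|v\|_j\le C_\sigma\big(\|(\sigma-\mathsf A)v\|_j+\|v\|_{j-1}\big).
\end{equation}
Hence $\sigma-\mathsf A$ is semi-Fredholm. It is invertible for large $\re\sigma$. So the spectrum in $\re\sigma>-1$ consists of isolated eigenvalues of finite multiplicity. The resolvents for different $j$ agree on smooth elements, by analytic continuation from large $\re\sigma$. The Riesz projections have finite rank and smooth elements are dense, so their ranges are independent of $j$ and consist of smooth elements. By Theorem \ref{HV}(1), only finitely many eigenvalues lie in $\re\sigma\ge0$. Let $\Pi$ be the sum of their projections. It is real and bounded at every level $j\ge s_*$. Fix $s>s_*$ so large that Theorem \ref{HV}(1) holds for $j=s$.

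\emph{Step 2: controllability.} Allow for the moment an arbitrary one-form $\theta(t,x)$ in place of $\sum\phi_i\theta_i$. With $b_1=b-b_0$, the linearization of \eqref{red} is
\begin{equation}\label{ctl}
\cL_{b_0}\big(u+g'(b_1(t))\big)+\widetilde\delta^*\big(\Upsilon'(b_1(t))+\theta\big)=0,
\end{equation}
where $\Upsilon'(b')=D\Upsilon g'(b')$ for constant $b'$. The terms with undifferentiated $b_1$ cancel.

Let $\psi$ be a real solution of $\cL_{b_0}\psi=0$ with data in the range of $\Pi$. By Theorem \ref{HV}(2), $D\Upsilon\psi=0$ and $\psi=g'(b')+\delta^*\omega$, with $b'$ and $\omega$ real. Let $\zeta(t)$ be smooth, equal to $0$ for $t\le1$ and to $1$ for $t\ge2$. Define
\[
\widetilde\psi=\psi-\delta^*(\zeta\omega),\qquad b_1=\zeta b',\qquad\theta=D\Upsilon\widetilde\psi-\zeta\Upsilon'(b'),\qquad u=\widetilde\psi-\zeta g'(b').
\]
Since $\widetilde\psi$ solves the linearization of \eqref{ein}, equation \eqref{ctl} holds. The controls $\dot b_1$ and $\theta$ are supported in $1\le t\le2$. Moreover $u=\psi$ for $t\le1$ and $u=0$ for $t\ge2$.

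Consider the linear map which sends smooth controls $(\dot b_1,\theta)$, compactly supported in $0<t<3$, to $\Pi(u,\pi)|_{t=3}$ for the solution with zero initial data. It has just been shown to be onto the range of $\Pi$. It is continuous, and finite sums $\sum\phi_i(t)\theta_i(x)$ with $\theta_i$ smooth on $\overline\Omega$ are dense. As the range is finite-dimensional, finitely many $\theta_i$ suffice for surjectivity. Fix them.

Now $(\Pi(u,\pi),w)$ satisfies a finite-dimensional linear control system with input $\dot w$. Every state can be steered to zero: first bring $w$ to zero, and then use the controls above. By the pole shifting theorem \cite{Son}, some linear feedback $\dot w=\ell(v)$, depending only on $(\Pi(u,\pi),w)$, makes this system exponentially stable. Then $A_{b_0}$ has no eigenvalue in $\re\sigma\ge0$ on $X_{s-1}(D_0)$. Indeed, an eigenvector would satisfy $\Pi(u,\pi)=0$ and $w=0$, so it would be an eigenvector of $\mathsf A$ in the kernel of $\Pi$.

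\emph{Step 3: decay on $D_0$.} For a generator $A$ and smooth $v$,
\begin{equation}\label{exp}
(\sigma-A)^{-1}v=\sum_{i=0}^{n-1}\frac{(A+1)^iv}{(\sigma+1)^{i+1}}+\frac{(\sigma-A)^{-1}(A+1)^nv}{(\sigma+1)^n}.
\end{equation}
Recall also that if $\sigma-A$ is locally uniformly bounded below on a connected set which meets the resolvent set, then that set lies in the resolvent set.

Write $A_b=A_b^{\circ}+B_b\ell$, where $A_b^\circ$ is the operator without feedback and $B_b$ maps $\R^N$ to smooth elements. Use Theorem \ref{HV}(1) for bounded $\re\sigma$ and the energy estimate for large $\re\sigma$. They give $\|(\sigma-A_b^\circ)^{-1}\|\lesssim|\sigma|^{L_1}$ on $X_s(D_0)$, for some integer $L_1$, when $\re\sigma\ge-\alpha_0$ and $|\sigma|$ is large. By \eqref{exp}, $(\sigma-A_b^\circ)^{-1}B_b=O(|\sigma|^{-1})$ there. A Neumann series then gives the same bound $|\sigma|^{L_1}$ for $A_b$.

For the remaining bounded set of $\sigma$, there is $0<\alpha<\min(\alpha_0,\frac12)$ such that $\|v\|_s\lesssim\|(\sigma-A_b)v\|_s$ when $\re\sigma\ge-\alpha$ and $b$ is near $b_0$. Otherwise there would be $b_n\to b_0$, $\sigma_n\to\sigma$ with $\re\sigma\ge0$, and $v_n$ with $\|v_n\|_s=1$ and $\|(\sigma_n-A_{b_n})v_n\|_s\to0$. Inequality \eqref{fred} holds uniformly for $A_{b_n}$ by Theorem \ref{rs}. By Rellich's theorem a weak limit of the $v_n$ is then a nonzero eigenvector of $A_{b_0}$, contrary to Step 2.

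So the resolvent is $O((1+|\sigma|)^{L_1})$ on $\re\sigma\ge-\alpha$. Take $n=L:=L_1+2$ in \eqref{exp}, and move the line of Laplace inversion to $\re\sigma=-\alpha$. This proves \eqref{decay} on $D_0$ for $j=s$.

\emph{Step 4: decay on $\Omega$.} Restriction to $D_0$ commutes with the evolution, because $\partial D_0$ is outflow and $\ell$ only involves $D_0$. In $\Omega\setminus D_0$, future causal curves move away from $D_0$ with radial speed bounded below. Hence a solution whose data restrict to zero in $X_s(D_0)$ vanishes on $\Omega$ after a fixed time $T_0$. If $\mathcal E$ is Stein's extension from $D_0$, it follows that
\[
e^{(t+T_0)A_b}v=e^{T_0A_b}\mathcal E\big((e^{tA_b}v)|_{D_0}\big).
\]
This gives \eqref{decay} on $\Omega$ for $j=s$. For $j>s$ and $z=e^{tA_b}v$, Theorem \ref{rs} gives
\[
\tfrac{\mathrm d}{\mathrm dt}\|z\|_{j,b}^2\le-2\|z\|_{j,b}^2+C\big(\|e^{tA_b}A_bv\|_{j-1}^2+\|e^{tA_b}v\|_{j-1}^2\big).
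\]
Since $\alpha<1$, \eqref{decay} follows by induction on $j$.
\end{proof}

From now on $\theta_i$, $\ell$, $s$, $\alpha$ and $L$ are fixed, and $\gamma=\alpha/2$. They do not depend on the initial data or on the discretization.

\section{Global Solutions of the Reduced System}
Near $U_*$ the map $\cF$ is smooth from $\R^4\times X_{j+1}$ to $\R^4\times X_j$ for $j\ge s$. For $b_1$ near $b_0$ and small $\|U-U_*\|_s$, Moser's estimates give
\begin{equation}\label{quad}
\|F(b,v)-A_{b_1}v\|_j\lesssim\big(|b-b_1|+\|v\|_s\big)\|v\|_{j+1}.
\end{equation}
The usual energy method gives local smooth solutions of \eqref{sys}, which continue as long as $\|U-U_*\|_s$ stays small.

\begin{theorem}\label{glob}
For every $j\ge s$ there are $j_1$ and $\varepsilon_0>0$ with the following property. If $U(0)$ is smooth and $\varepsilon:=\|U(0)-U_*\|_{j_1}\le\varepsilon_0$, then \eqref{sys} has a global smooth solution, and for some $b_\infty$
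\begin{equation}\label{gd}
\|v(t)\|_j+|b(t)-b_\infty|\lesssim\varepsilon e^{-\gamma t}.
\end{equation}
Moreover, let $Z=(\hat b,z)$ solve $\dot Z=D\cF(U(t))Z+\mathcal H(t)$ with $Z(0)=0$, where $\mathcal H$ is smooth and $\|\mathcal H(t)\|_{j_1}\le e^{-\gamma t}$. Then
\begin{equation}\label{gl}
\|z(t)\|_j\lesssim e^{-\gamma t},\qquad|\hat b(t)|\lesssim1 .
\end{equation}
\end{theorem}

As in \cite{Fang}, the proof combines decay with a loss of derivatives and a growing bound without loss. What matters in the following lemma is that the growth rate $K$ does not depend on $j$.

\begin{lemma}\label{grow}
For a smooth metric $g(t)$ put $A(t)=A_{b_0}+A^0_{g(t)}-A^0_{g_{b_0}}$ and $\eta_l=\|g-g_{b_0}\|_{H^{l+1}}+\|\partial_tg\|_{H^l}$. There is $K>0$ such that for every $j\ge s$ and some $\delta=\delta(j)>0$ the following holds. If $z$ is smooth, $\dot z=A(t)z+f$, and $\eta_s\le\delta$ and $\eta_j\|z\|_s\le\delta\|z\|_j$ on $[0,t]$, then
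\[
\|z(t)\|_j\lesssim e^{Kt}\|z(0)\|_j+\int_0^te^{K(t-t')}\big(\|f\|_j+\eta_j\|f\|_s\big)\,\mathrm dt' .
\]
\end{lemma}

\begin{proof}
The functions $z_i=A(t)^iz$ satisfy $\dot z_i=Az_i+f_i$, where $f_0=f$ and $f_{i+1}=\dot Az_i+Af_i$. If $l,l'\ge s$ and $l+l'\le j+s$, interpolation gives $\eta_l\eta_{l'}\lesssim\eta_s\eta_j$ and $\eta_l\|y\|_{l'}\lesssim\eta_j\|y\|_s+\eta_s\|y\|_j$ for any $y$. Together with Moser's estimates this shows, for $l\ge s$ and $i+l\le j$,
\[
\|z_i\|_l\lesssim\|z\|_j,\quad\eta_l\|z_i\|_s\lesssim\delta\|z\|_j,\quad\|f_i\|_l\lesssim\rho:=\delta\|z\|_j+\|f\|_j+\eta_j\|f\|_s .
\]
Let $E_l=\sum_{i=0}^{j-l}\|z_i\|^2_{l,g(t)}$, and repeat the computation \eqref{id} with $g(t)$ in place of $g_{b_0}$. The boundary terms keep their sign. The other terms, and the time derivative of the norms, produce changes of size $O(\delta\|z\|_j^2)$. Since $Az_i=z_{i+1}$, Theorem \ref{rs} gives
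\[
\tfrac12\dot E_s\le K_0E_s+C\rho\|z\|_j,\qquad\tfrac12\dot E_l\le C_1E_{l-1}+C\rho\|z\|_j\quad(s<l\le j),
\]
where $K_0\ge0$ depends only on $s$. The sum $E=\sum_lC_1^{j-l}E_l$ is equivalent to $\|z\|_j^2$ and satisfies $\frac12\dot E\le(K_0+1)E+C\rho E^{1/2}$. For small $\delta$ the claim follows with $K=K_0+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{glob}]
Suppose that $\|v(t)\|_s\le\varepsilon^{1/2}e^{-\gamma t}$ on $[0,T]$. Then $|b(t)-b_0|\lesssim\varepsilon^{1/2}$ and $|b(t)-b(T)|\lesssim\varepsilon^{1/2}e^{-\gamma t}$. Apply Lemma \ref{grow} at level $j_1$ with $g=g_b+u$ and $z=v$. Here $\eta_l\lesssim|b-b_0|+\|v\|_l$ and $\|f\|_l\lesssim\varepsilon^{1/2}\|v\|_l$, so the hypotheses hold for small $\varepsilon$. Gronwall's inequality gives $\|v\|_{j_1}\lesssim\varepsilon e^{(K+1)t}$.

Next use Duhamel's formula for $A_{b(T)}$. By \eqref{decay} and \eqref{quad}, for $l-L-1\ge s$,
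\begin{equation}\label{desc}
\|v\|_l\lesssim\varepsilon e^{\nu t}\quad\Longrightarrow\quad\|v\|_{l-L-1}\lesssim\varepsilon e^{\max(\nu-\gamma,-\gamma)t}.
\end{equation}
The exponent $-\gamma$ is reached after a number of steps which depends only on $K$ and $\gamma$. Thus $\|v\|_j\lesssim\varepsilon e^{-\gamma t}$ if $j_1$ is large enough. For small $\varepsilon$ this improves the assumption, so the solution is global. Integration of $\dot b$ completes the proof of \eqref{gd}.

For \eqref{gl}, fix a large level $j_2$, and increase $j_1$ so that \eqref{gd} holds at level $j_2+1$. Then $\eta_{j_2}\lesssim\varepsilon$, and $\dot z-A(t)z=O(\varepsilon\|Z\|_{j_2}+e^{-\gamma t})$ in $X_{j_2}$. Also $|\mathrm d\hat b/\mathrm dt|\lesssim\|z\|_s+e^{-\gamma t}$. Lemma \ref{grow} gives $\|Z\|_{j_2}\lesssim e^{\nu t}$, where $\nu\ge K+1$ may be taken to be an odd multiple of $\gamma/2$. For $s<l\le j_2$,
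\[
\|\dot z-A_{b_\infty}z\|_{l-1}\lesssim e^{-\gamma t}(\|Z\|_l+1).
\]
As in \eqref{desc}, each loss of $L+1$ derivatives lowers the exponent for $z$ by $\gamma$. The exponent for $\hat b$ is lowered likewise while it stays positive. From $\nu=\gamma/2$, one step shows that $Z$ is bounded, and a further step gives \eqref{gl}. The number of steps is independent of $j_2$.
\end{proof}

For $U=(b,v)$, let $\la\cdot,\cdot\ra_U$ denote $\la\cdot,\cdot\ra_{s,g_b+u}$, extended by the Euclidean product on $\R^4$. The computation \eqref{id} shows that, after enlarging $K$,
\begin{equation}\label{K}
\la D\cF(U)Z,Z\ra_U\le K\|Z\|_U^2,\qquad Z\in\R^4\times X_{s+1},
\end{equation}
whenever $\|U-U_*\|_{s+1}$ is small. This $K$ is now fixed as well.

\section{The Discrete Spectral Gap}
\subsection{$H^{s+m+1}$-conforming finite element spaces}
Let $\{\mathcal T_h\}$ be a shape regular, quasi-uniform family of tetrahedral grids on $\Omega$. Given an integer $m\ge3$, let $S_h$ be the $C^{s+m}$ finite element space of \cite{HLW} of a fixed degree $k\ge8(s+m)+1$. Put
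\[
V_h=S_h^{10}\times S_h^{10}\times\R^N\subset X_{s+m}.
\]
Only two properties of $V_h$ are used. There is a linear map $I_h:X_s\to V_h$ such that, for $s\le i\le l\le s+m$,
\begin{equation}\label{JB}
\|v-I_hv\|_i\lesssim h^{l-i}\|v\|_l\quad(v\in X_l),\qquad\|y\|_l\lesssim h^{i-l}\|y\|_i\quad(y\in V_h).
\end{equation}
To obtain $I_h$, extend, mollify at scale $h$ with a kernel having sufficiently many vanishing moments, and take the nodal interpolant. On $w$ and $b$, $I_h$ is the identity.

\subsection{The scheme}
For $U=(b,v)\in\R^4\times V_h$ near $U_*$, define $F_h(b,v)\in V_h$ by
\begin{equation}\label{gal}
\la F_h(b,v),y\ra_U=\la F(b,v),y\ra_U-h^{2m-1}(v,y)_{s+m},\qquad\forall y\in V_h .
\end{equation}
The last term is a Galerkin form of Kreiss--Oliger dissipation \cite{KO}. Put $\cF_h(U)=((w_1,\dots,w_4),F_h(b,v))$. Clearly $\cF_h(b,0)=0$.

Fix an explicit Runge--Kutta method of order $p\ge1$, with stability polynomial $R$. Assume that it is \emph{strongly stable}: there is $\lambda_*>0$ such that $\|R(B)\|\le1$ for every operator $B$ on a Euclidean space with $\|B\|\le\lambda_*$ and $\la By,y\ra\le0$ for all $y$. The three-stage third order methods have this property \cite{Tad}. So does the classical fourth order method, when two of its steps are counted as one \cite{SS}.

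Let $\tau=\lambda h$ and $t_n=n\tau$. Denote one step of the method by $\Phi_h$ for the vector field $\cF_h$, and by $\Phi$ for $\cF$. The fully discrete scheme is
\begin{equation}\label{scheme}
U_h^0=I_hU(0),\qquad U_h^{n+1}=\Phi_h(U_h^n),\qquad U_h^n=(b_h^n,v_h^n).
\end{equation}
Each stage requires the solution of one sparse positive definite system.

The polynomial $|R(i\eta)|^2$ is nonconstant, and it is at most $1$ for small real $\eta$. Also $R'/R=1+O(|z|)$ near $z=0$. Hence there are an integer $d\ge1$ and $c_R,\lambda_1>0$ with
\begin{equation}\label{rk}
\log|R(z)|\le\re z+\tfrac12|\re z|-c_R|\im z|^{2d},\qquad|z|\le\lambda_1 .
\end{equation}

\subsection{Linear stability}
Let $A_{h,b}=D_vF_h(b,0)$, so that
\[
\la A_{h,b}z,y\ra_{s,b}=\la A_bz,y\ra_{s,b}-h^{2m-1}(z,y)_{s+m},\qquad z,y\in V_h .
\]

\begin{theorem}\label{gap}
Let $m>4d(L+1)$ and let $\lambda>0$ be sufficiently small. Then, for $b$ near $b_0$ and small $h$,
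\[
\|R(\tau A_{h,b})^ny\|_s\lesssim h^{-L-1}e^{-\gamma t_n/2}\|y\|_s,\qquad\forall y\in V_h,\ n\ge0 .
\]
\end{theorem}

The proof rests on two lemmas. The first turns \eqref{R} into a statement about trial functions.

\begin{lemma}\label{mult}
For $b$ near $b_0$ there are linear operators $T$ and $\mathcal K$ such that $\|Ty\|_{j+1}\lesssim\|y\|_j$ and $\|\mathcal Ky\|_j\lesssim\|y\|_s$ for every $j\ge s-1$, and
\[
\re\la\mathcal Ky-A_b(y+Ty),y\ra_{s,b}\ge\tfrac12\|y\|_{s,b}^2,\qquad\forall y\in X_{s+1}.
\]
\end{lemma}

\begin{proof}
Let $Q=(1-\Delta)^{-1}$ on $\R^3$, acting componentwise. Commute $\chi$ and $Q^{1/2}$ through the coefficients of \eqref{ip}, extended to $\R^3$. Each commutator is one order lower, so
\[
\re\la\chi Q\chi f,f\ra_{s,b}\ge c_1\|\chi f\|_{s-1}^2-C\|f\|_{s-1}\|f\|_{s-2}
\]
with $c_1>0$. Put $T=C_2\chi Q\chi A_b$. As $Ty$ vanishes near $\partial\Omega$, the polarized form of \eqref{id} has no boundary term and gives
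\[
\la A_bTy,y\ra_{s,b}=-\la Ty,A_by\ra_{s,b}+O(\|Ty\|_s\|y\|_s).
\]
Take $f=A_by$, and choose $C_2$ so large that the term $\|\chi A_by\|^2_{s-1}$ in \eqref{R} is absorbed. Then
\[
\re\la A_b(y+Ty),y\ra_{s,b}\le-\tfrac34\|y\|_{s,b}^2+C\|y\|_{s-1}^2 .
\]
By Rellich's theorem and density, there is a finite-dimensional space of smooth elements on whose $\la\cdot,\cdot\ra_{s,b_0}$-orthogonal complement $\|y\|_{s-1}/\|y\|_s$ is as small as desired. Let $\mathcal K$ be a large multiple of the orthogonal projection onto this space. The claim follows after shrinking the neighborhood of $b_0$.
\end{proof}

\begin{lemma}\label{res}
Let $m>4d(L+1)$ and $\sigma_h=h^{-1+1/(4d)}$. For $b$ near $b_0$, small $h$, $\re\sigma\ge-\gamma$ and $|\sigma|\le2\sigma_h$, the operator $\sigma-A_{h,b}$ is invertible on $V_h$, and
\[
\|(\sigma-A_{h,b})^{-1}y\|_s\lesssim(1+|\sigma|)^L\|y\|_s .
\]
\end{lemma}

\begin{proof}
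Drop the index $b$, and write $\la\cdot,\cdot\ra$ for $\la\cdot,\cdot\ra_{s,b}$. Let $\varrho=\varrho_0(1+|\sigma|)$. Extension and mollification at scale $1/\varrho$ give an operator $J$, uniformly bounded on each $X_j$, with
\[
\|y-Jy\|_{s-1}\lesssim\varrho^{-1}\|y\|_s,\qquad\|Jy\|_{s+i}\lesssim\varrho^i\|y\|_s .
\]
Given $y\in V_h$, define
\[
z_1=T(y-Jy),\qquad z_2=\int_0^\infty e^{-\sigma t}e^{tA}(\mathcal Ky-ATJy)\,\mathrm dt .
\]
By Lemma \ref{mult} and \eqref{decay}, for $0\le i\le m$,
\begin{equation}\label{z12}
\|z_1\|_s\lesssim\varrho^{-1}\|y\|_s,\qquad\|z_1\|_{s+m}\lesssim\|y\|_{s+m-1},\qquad\|z_2\|_{s+i}\lesssim\varrho^{i+L}\|y\|_s .
\end{equation}
Since $(\sigma-A)z_2=\mathcal Ky-ATJy$,
\[
(\sigma-A)(y+z_1+z_2)=\sigma y+\sigma z_1+\mathcal Ky-A(y+Ty).
\]
Now $\re\sigma>-\frac14$ and $\|\sigma z_1\|_s\lesssim\varrho_0^{-1}\|y\|_s$. For a large fixed $\varrho_0$, Lemma \ref{mult} therefore gives
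\[
\re\la(\sigma-A)(y+z_1+z_2),y\ra\ge\tfrac18\|y\|_{s,b}^2 .
\]

Let $z=y+I_h(z_1+z_2)\in V_h$ and $[y]^2=\|y\|_{s,b}^2+h^{2m-1}\|y\|_{s+m}^2$. By \eqref{JB} and $|\sigma|\lesssim h^{-1}$, every $\hat z\in X_{s+m}$ satisfies
\[
\big|\la(\sigma-A_h)I_h\hat z-(\sigma-A)\hat z,y\ra\big|\lesssim h^{m-1}\|\hat z\|_{s+m}\|y\|_s .
\]
Apply this to $\hat z=z_1+z_2$ and use \eqref{z12}. The result is
\[
\re\la(\sigma-A_h)z,y\ra\ge\tfrac18[y]^2-C\big(h^{m-1}\|y\|_{s+m-1}+h^{m-1}\varrho^{m+L}\|y\|_s\big)\|y\|_s .
\]
The first error term is controlled by the dissipation, because by interpolation
\[
h^{m-1}\|y\|_{s+m-1}\lesssim(h^m\|y\|_{s+m})^{1-1/m}\|y\|_s^{1/m}\lesssim h^{1/4}[y].
\]
For the second, $m>4d(L+1)$ implies $h^{m-1}\sigma_h^{m+L}\to0$. So $\re\la(\sigma-A_h)z,y\ra\gtrsim\|y\|_s^2$ for small $h$, while $\|z\|_s\lesssim\varrho^L\|y\|_s$. Thus the adjoint of $\sigma-A_h$ is bounded below by a multiple of $\varrho^{-L}$. As $V_h$ is finite-dimensional, the lemma follows.
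\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
By \eqref{JB}, $\|A_{h,b}\|\le C_3/h$ in the norm $\|\cdot\|_{s,b}$. By \eqref{K}, the numerical range of $A_{h,b}$ lies in $\re\sigma\le K$. Let
\[
\mathcal D=\{|\sigma|<2C_3/h,\ \re\sigma<K+1\}\setminus\{\re\sigma\ge-\gamma,\ |\im\sigma|\le\sigma_h\}.
\]
These two facts and Lemma \ref{res} show that the spectrum lies in $\mathcal D$, and that the resolvent is $O(h^{-L})$ on $\partial\mathcal D$.

Let $2C_3\lambda\le\lambda_1$, so that \eqref{rk} applies to $\tau\sigma$ for $\sigma\in\overline{\mathcal D}$. If $\re\sigma\le-\gamma$, then $\log|R(\tau\sigma)|\le-\gamma\tau/2$. Otherwise $|\im\sigma|\ge\sigma_h$, and for small $h$
\[
\log|R(\tau\sigma)|\le\tfrac32(K+1)\tau-c_R\lambda^{2d}h^{1/2}\le-\gamma\tau/2 .
\]
The length of $\partial\mathcal D$ is $O(h^{-1})$, so the theorem follows from
\[
R(\tau A_{h,b})^n=\frac1{2\pi i}\int_{\partial\mathcal D}R(\tau\sigma)^n(\sigma-A_{h,b})^{-1}\,\mathrm d\sigma .\qedhere
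\]
\end{proof}

\section{The Fully Discrete System and Error Estimates}
A state $U=(b,v)$ determines the metric $g_b+u$ and its space-time derivatives up to order two on a time slice, with $\partial_t^2g$ taken from \eqref{sys}. It therefore determines a curvature tensor. Let $g_h^n$, $\mathbf E_h^n$ and $\mathbf B_h^n$ be the metric and the electric and magnetic parts of the Weyl tensor determined by $U_h^n$. The last two are exactly symmetric and traceless with respect to the induced discrete metric.

\begin{theorem}\label{main}
Consider a strongly stable explicit Runge--Kutta method of order $p$. There is $m_0$ such that for every $m\ge m_0$ and every sufficiently small $\lambda>0$ there are $j_1$, $\varepsilon_0$, $h_0$ and $C$ with the following property. Let $U(0)$ be smooth with $\|U(0)-U_*\|_{j_1}\le\varepsilon_0$, and let $h\le h_0$. Then the solution $U$ of \eqref{sys} and the solution $U_h^n$ of \eqref{scheme} exist for all time, and
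\begin{equation}\label{m1}
\sup_{n\ge0}\|U_h^n-U(t_n)\|_s\le Ch^p .
\end{equation}
There are parameters $b_h^\infty$ such that
\begin{equation}\label{m2}
\|v_h^n\|_s+|b_h^n-b_h^\infty|\le Ce^{-\gamma t_n/4},\qquad|b_h^\infty-b_\infty|\le Ch^p .
\end{equation}
If the data are admissible, then $g=g_b+u$ solves Einstein's equations \eqref{ein} on $[0,\infty)\times\Omega$, and \eqref{goal} holds.
\end{theorem}

The proof compares $U_h^n$ with a corrected exact solution up to a time of order $\log(1/h)$, and uses Theorem \ref{gap} afterwards. In the next two lemmas $m\ge p+2$ is fixed, $j_1$ is large, and $\lambda$, $\varepsilon=\|U(0)-U_*\|_{j_1}$ and $h$ are small.

\begin{lemma}\label{strang}
Given $j\ge s$, and with $j_1$ large enough, there are $U_i(t)=(b_i(t),v_i(t))$, $p\le i\le m-2$, independent of $\tau$, with $U_i(0)=0$, $|b_i|\lesssim1$ and $\|v_i\|_j+\|\dot U_i\|_j\lesssim e^{-\gamma t}$, such that $\widetilde U=U+\sum_i\tau^iU_i$ satisfies
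\[
\sup_{t\ge0}\|\widetilde U(t+\tau)-\Phi(\widetilde U(t))\|_s\lesssim\tau^m .
\]
\end{lemma}

\begin{proof}
The map $\Phi$ is smooth in $\tau$ and in its argument, with a finite loss of derivatives. Expand the defect in powers of $\tau$. The terms of degree at most $p$ vanish by the order conditions. For $p\le i\le m-2$, the coefficient of $\tau^{i+1}$ is
\[
\dot U_i-D\cF(U)U_i-\mathcal H_i .
\]
Here $\mathcal H_i$ is a smooth function, with a finite loss of derivatives, of $U,U_p,\dots,U_{i-1}$ and finitely many of their time derivatives. Since $\Phi(b,0)=(b,0)$, it vanishes when all the $v$-components and all the time derivatives vanish.

Proceed by induction on $i$. The bounds already obtained give $\mathcal H_i=O(e^{-\gamma t})$, in any prescribed norm if $j_1$ is large. Define $U_i$ by setting the coefficient to zero, with $U_i(0)=0$. It satisfies \eqref{gl}. Its time derivatives decay by its equation, because $D\cF(b,0)(\hat b,0)=0$. There are finitely many steps, so finitely many derivatives are lost. Finally, the Taylor remainder is $O(\tau^m)$ uniformly in $t$, since all its arguments are uniformly bounded.
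\end{proof}

Take $j$ equal to $s+m+1$ plus the number of stages, and put $W^n=I_h\widetilde U(t_n)$.

\begin{lemma}\label{step}
If $Y\in\R^4\times V_h$ and $\|Y-W^n\|_s\le h^2$, then
\[
\|\Phi_h(Y)-W^{n+1}\|_{W^{n+1}}\le\big(1+(2K+1)\tau\big)\|Y-W^n\|_{W^n}+C\tau h^{m-1}.
\]
\end{lemma}

\begin{proof}
\emph{Consistency.} Let $\widehat Y$ be close to $U_*$ in $\|\cdot\|_{s+m+1}$, and let $Y'\in\R^4\times V_h$ satisfy $\|Y'-I_h\widehat Y\|_s\lesssim h^2$. By \eqref{gal}, $\cF_h(Y')$ is an orthogonal projection of $\cF(Y')$ plus a dissipative term of norm $O(h^{m-1}\|Y'\|_{s+m})$. Hence \eqref{JB} gives
\begin{equation}\label{cons}
\|\cF_h(Y')-I_h\cF(\widehat Y)\|_s+\|\cF_h(Y')-\cF(Y')\|_s\lesssim h^{m-1}+h^{-1}\|Y'-I_h\widehat Y\|_s .
\end{equation}
Apply this stage by stage, with $\widehat Y$ the stages of $\Phi$ starting at $\widetilde U(t_n)$. With Lemma \ref{strang} it gives $\|\Phi_h(W^n)-W^{n+1}\|_s\lesssim\tau h^{m-1}$. It also shows that, for every starting value $Y$ as in the statement, all stages $Y'$ of $\Phi_h$ satisfy
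\begin{equation}\label{st}
\begin{gathered}
\|\cF_h(Y')-\cF(Y')\|_s\lesssim h,\qquad\|Y'-U_*\|_{s+1}\lesssim\varepsilon+h,\\
\|Y'-W^n\|_s\lesssim h(\varepsilon+h).
\end{gathered}
\end{equation}

\emph{Stability.} Define the operator $G(Y')$ on $\R^4\times V_h$ by
\[
\la G(Y')Z,Z'\ra_{Y'}=\la D\cF(Y')Z,Z'\ra_{Y'}-h^{2m-1}(z,z')_{s+m},
\]
where $z,z'$ are the $V_h$-components of $Z,Z'$. Differentiating \eqref{gal} gives $G(Y')$ and one further term, in which the derivative of the inner product acts on $\cF(Y')-\cF_h(Y')$. The inner product depends only on the point values of the metric. So \eqref{st} gives $D\cF_h(Y')=G(Y')+O(h)$ in the operator norm of $\|\cdot\|_s$.

Write $G=G(W^n)$. By \eqref{JB} and \eqref{st}, $\|G\|\lesssim h^{-1}$ and
\[
\|G(Y')-G\|\lesssim h^{-1}\|Y'-W^n\|_s\lesssim\varepsilon+h .
\]
Differentiation of the stage equations now yields
\[
D\Phi_h(Y)=R(\tau G)+O(\tau(\varepsilon+h)).
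\]
By \eqref{K} and strong stability, $R(\tau(G-K))$ is a contraction for $\|\cdot\|_{W^n}$ if $\lambda$ is small. Since $R'(0)=1$, also $\|R(\tau G)-R(\tau(G-K))\|_{W^n}\le2K\tau$ for small $\lambda$. The norms $\|\cdot\|_{W^n}$ and $\|\cdot\|_{W^{n+1}}$ differ by a factor $1+O(\tau(\varepsilon+h))$. Take $\varepsilon$ and $h$ small, and integrate $D\Phi_h$ along the segment from $W^n$ to $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\kappa=p+2L+4$, and choose
\[
m_0>\max\big\{4d(L+1),\ \kappa+2+(2K+1)\kappa/\gamma\big\}.
\]
This is possible because $K$, $L$ and $\gamma$ were fixed before the discretization. Let $n_1$ be the first index with $t_{n_1}\ge(\kappa/\gamma)\log(1/h)$.

\emph{The range $n\le n_1$.} Since $U_h^0=W^0$, Lemma \ref{step} and induction give
\[
\|U_h^n-W^n\|_s\lesssim h^{m-1}e^{(2K+1)t_n}\lesssim h^{\kappa+1}.
\]
For small $h$ this is at most $h^2$, as the induction requires. By Lemma \ref{strang} and \eqref{JB}, $\|W^n-U(t_n)\|_s\lesssim h^p$. Hence \eqref{m1} holds in this range. The $v$-component of $W^n$ is $O(e^{-\gamma t_n})$, so
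\begin{equation}\label{early}
\|v_h^n\|_s\lesssim e^{-\gamma t_n}\quad(n\le n_1),\qquad\|v_h^{n_1}\|_s\lesssim h^\kappa .
\end{equation}

\emph{The range $n\ge n_1$.} Let $\bar b=b_h^{n_1}$, which is within $O(\varepsilon+h)$ of $b_0$. By \eqref{quad}, \eqref{JB} and \eqref{gal}, for $v\in V_h$ and small $|b-\bar b|+\|v\|_s$,
\[
\|F_h(b,v)-A_{h,\bar b}v\|_s\lesssim h^{-1}\big(|b-\bar b|+\|v\|_s\big)\|v\|_s .
\]
As $\tau\|A_{h,\bar b}\|\lesssim1$, the stage equations give $|b_h^{n+1}-b_h^n|\lesssim\tau\|v_h^n\|_s$ and
\[
v_h^{n+1}=R(\tau A_{h,\bar b})v_h^n+O\big(\tau h^{-1}(|b_h^n-\bar b|+\|v_h^n\|_s)\|v_h^n\|_s\big).
\]
Let $\Theta_n=\max_{n_1\le i\le n}e^{\gamma(t_i-t_{n_1})/4}\|v_h^i\|_s$. While $\Theta_n$ is small, $|b_h^n-\bar b|\lesssim\Theta_n$. The discrete Duhamel formula, Theorem \ref{gap} and \eqref{early} then yield
\[
\Theta_{n+1}\le C_4h^{\kappa-L-1}+C_4h^{-L-2}\Theta_n^2 .
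\]
Because $\kappa-2L-3>0$, induction gives $\Theta_n\le2C_4h^{\kappa-L-1}$ for all $n\ge n_1$ when $h$ is small. In particular the scheme is defined for all $n$, and $b_h^n$ has a limit $b_h^\infty$.

Thus $U_h^n$ stays within $O(h^{\kappa-L-1})$ of $(\bar b,0)$, and $\kappa-L-1\ge p$. By \eqref{gd}, $U(t_n)$ stays within $O(h^\kappa)$ of $(b(t_{n_1}),0)$. Since $|\bar b-b(t_{n_1})|\lesssim h^p$, this proves \eqref{m1} and the second bound in \eqref{m2}. The first bound in \eqref{m2} follows from \eqref{early}, from $h^{\kappa-L-1}\le h^{\kappa/2}\lesssim e^{-\gamma t_{n_1}/2}$, and from summing the increments of $b_h^n$.

Finally, $s\ge4$ gives $H^{s-1}(\Omega)\subset L^\infty(\Omega)$. So near $U_*$ the metric in $W^{2,\infty}$ and the curvature in $L^\infty$ are Lipschitz functions of $U\in\R^4\times X_s$. Hence \eqref{m1} implies \eqref{goal}. That admissible data give solutions of \eqref{ein} was shown in Section 3.1.
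\end{proof}

\begin{remark}
For admissible data, the same Lipschitz bound shows that the residual of \eqref{ein} determined by $U_h^n$ is $O(\min\{h^p,e^{-\gamma t_n/4}\})$ in $L^\infty(\Omega)$. This includes the Hamiltonian and momentum constraints. The estimates \eqref{m1} and \eqref{m2} do not require admissibility, so small smooth constraint violations in the data also decay.
\end{remark}

\section{Conclusion}
A fully discrete finite element method reproduces the nonlinear stability of slowly rotating Kerr--de Sitter black holes, and its error has the full order of the time integrator uniformly in time. The required degree is large and has not been computed. The feedback is defined through finitely many modes of the Schwarzschild--de Sitter background and is not given in closed form. The proof uses exponential decay, and therefore $\Lambda>0$. It does not cover Kerr black holes, rapid rotation, or elements of low order with the usual energy inner product.

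\end{document}
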